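# Uniqueness of bounded weak solutions of the inhomogeneous Landau equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that bounded weak solutions of the spatially inhomogeneous Landau equation with polynomial decay in velocity are unique in the absence of vacuum. The initial datum may be large and discontinuous. The result covers all exponents $-3\le\gamma\le1$, including the Coulomb case. It holds in the whole space, on the torus, and in $C^2$ domains with the Maxwell boundary condition, with no compatibility conditions.

## 1. Introduction

### 1.1. Results

Write $Y=\partial_t+v\cdot\nabla_x$, $\nabla=\nabla_v$ and $\langle v\rangle=(1+|v|^2)^{1/2}$. For $\gamma\in[-3,1]$ the Landau equation is
$$Yf=\nabla\cdot\big(A[f]\nabla f-b[f]f\big)\quad\text{in }U=(0,T)\times\Omega\times\mathbb R^3,\tag{1.1}$$
where, with convolutions in $v$,
$$A[f]=a*f,\qquad a(v)=|v|^\gamma(|v|^2\mathrm{Id}-v\otimes v),\qquad b[f]=-2(|v|^\gamma v)*f .$$

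We take $\Omega=\{d>0\}$, where $d\in C^2(\mathbb R^3)$ is bounded together with its derivatives, $|\nabla_xd|\le1$, and $|\nabla_xd|=1$ on $\{|d|<d_0\}$ for some $d_0>0$. This includes bounded $C^2$ domains, their exteriors, half-spaces and slabs. The choice $d\equiv1$ gives $\mathbb R^3$, and hence also the periodic case.

Put $n=-\nabla_xd$, $\Sigma=(0,T)\times\partial\Omega\times\mathbb R^3$ and $\Sigma_\pm=\Sigma\cap\{\pm v\cdot n>0\}$. On $\Sigma_-$ we impose the Maxwell condition
$$f=\mathcal Rf:=(1-\iota)f(t,x,v^*)+\iota\,\mathcal M\int f(t,x,w)(w\cdot n)_+\,dw .\tag{1.2}$$
Here $v^*=v-2(v\cdot n)n$ and $\mathcal M=(2\pi\Theta^2)^{-1}e^{-|v|^2/2\Theta}$. The accommodation coefficient $\iota(x)\in[0,1]$ and the wall temperature $\Theta(x)$ are Lipschitz on $\mathbb R^3$, and $\Theta$ lies between two positive constants.

**Definition.** A *bounded weak solution* with datum $f_0$ is a distributional solution $f$ of (1.1) such that:

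- $0\le f\le M\langle v\rangle^{-20}$ for some $M<\infty$;
- $\nabla f\in L^2_{\rm loc}((0,T]\times\overline\Omega\times\mathbb R^3)$;
- the trace of $f$ (see §2.1) satisfies (1.2), and $f(t)\to f_0$ in $L^2_{\rm loc}$ as $t\to0$.

**Theorem 1.** *Let $f,g$ be bounded weak solutions with the same datum. If $\int f\,dv\ge\rho_0$ and $\int g\,dv\ge\rho_0$ a.e. for some $\rho_0>0$, then $f=g$.*

The density bound follows from a condition on the datum alone.

**Theorem 2.** *Assume one of the following, for some $\delta,r,R_0>0$.*

*(i) $\Omega=\mathbb R^3$, and for every $x_0$ there is $v_0$ with $|v_0|\le R_0$ such that $f_0\ge\delta$ on $B_r(x_0)\times B_r(v_0)$.*

*(ii) $f_0\ge\delta$ on $\Omega\times B_r(0)$.*

*Then, for any $T<\infty$, every bounded weak solution with datum $f_0$ has density bounded below on $(0,T)\times\Omega$. Consequently there is at most one such solution.*

### 1.2. Previous results

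In the spatially homogeneous Coulomb case, uniqueness of bounded solutions is due to Fournier [F].

For $\Omega=\mathbb R^3$ and $\gamma<0$, Henderson, Snelson and Tarfulea [HST] constructed solutions from large weighted $L^\infty$ data. They proved uniqueness for Hölder continuous data satisfying (i). Henderson and Wang [HW] weakened the continuity in $v$ to a logarithmic modulus. Snelson and Taylor [ST] treated hard potentials with Hölder data. Alonso, Gualdani and Sun [AGS] proved uniqueness of continuous solutions when a viscosity is added. The best large-data result we know is that of Wang [W], who proved uniqueness of *uniformly continuous* solutions decaying like $\langle v\rangle^{-44}$, for $\gamma<0$ and $\Omega=\mathbb R^3$. For small perturbations of a Maxwellian see [KGH].

In bounded domains, the uniqueness theorems we know are all perturbative:

- Guo, Hwang, Jang and Ouyang [GHJO] treat specular reflection.
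- Ouyang and Wu [OW] treat diffuse reflection and inflow, for small compatible $C^5$ perturbations.
- Kim and Seo [KS] treat small compatible perturbations with inflow or a nearly constant wall temperature.

For the general Maxwell condition, Carrapatoso and Mischler [CM] develop a near-equilibrium $L^\infty$ existence theory and leave uniqueness open.

Theorems 1 and 2 require no continuity, smallness or compatibility. Theorem 2(i) gives uniqueness at the $L^\infty$ regularity of the existence theory in [HST]. Theorem 1 settles the uniqueness question of [CM] for nonnegative solutions with exponential weights or polynomial weights of order at least $20$.

We do not treat vacuum, and we have not optimized the exponent $20$. Wang also allows distributional solutions and assumes ellipticity for only one of them, so his solution class and ours are not nested.

### 1.3. Method

The difference $h=f-g$ solves a linear equation with source $\nabla\cdot(A[h]\nabla g)$. For bounded data the natural size of $|\nabla g|^2$ is $1/t$, with a large constant, so Grönwall's lemma fails.

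We start from an idea of Deng and Sakamoto [DS] for the non-cutoff Boltzmann equation. In the first argument of the collision operator, $h$ need only be measured in a *negative* Sobolev norm in $v$, and hypoellipticity gives this norm extra regularity in $(t,x)$. They use the gain as integrability, and assume logarithmic regularity in $x$ of one solution. We instead pair the gain with the dissipation of $g$, viewed as a measure on space-time. There are three estimates.

1. The dissipation of $g$ in a space-time ball of radius $\ell$ at time $t$ is at most $C\ell^3(\ell/t)^\beta$, up to the boundary (§3).
2. The energy of $h$ controls its norm in $H^s_{t,x}H^{-s}_v$ for every $s<1/2$, up to the boundary (§4). With the first estimate, this handles scales $\ell\le t^{1+\kappa}$.
3. Since $h(0)=0$, its averages at scale $t^{1+\kappa}$ are smaller by a power of $t$ than the energy bound predicts (§5).

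The Fourier argument in §4 is in the tradition of [H, GLPS, B], and its multipliers are related to those of kinetic trace theory [M, NV]. We also use the anisotropic rescaling of [CSS], a weight modified at the wall as in [CM], and barriers in the spirit of [HST].

## 2. Preliminaries

We write $y=(t,x)$, $z=(y,v)$ and $\eta(q)=\min\{1,(q-1)_+\}$. Constants may depend on $\gamma,M,\rho_0,d,\iota,\Theta$. When a parameter $R\ge2$ is present, $X\lessapprox X'$ means $X\le CR^CX'$.

### 2.1. Traces

We use the standard trace theorem ([M, §4], [S, §4], [CM, Theorem 2.8]). Let $u$ be bounded and let $Yu=\nabla\cdot G+S$, with $\nabla u,G,S\in L^2_{\rm loc}([t_1,t_2]\times\overline\Omega\times\mathbb R^3)$. Then $u\in C([t_1,t_2];L^2_{\rm loc})$, and $u$ has a trace on $\Sigma$. The trace is linear in $u$, inherits continuous pointwise bounds, and equals the boundary value wherever $u$ is continuous up to $\Sigma$. For $p(u)=u$, $u^2$ or $u_+^2$, and compactly supported Lipschitz $\varphi$,
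$$\Big[\int p(u)\varphi\,dx\,dv\Big]_{t_1}^{t_2}+\int_\Sigma p(u)\varphi\,v\cdot n=\int p(u)Y\varphi-G\cdot\nabla(p'(u)\varphi)+Sp'(u)\varphi .\tag{2.1}$$
When $\varphi$ is not compactly supported, a cutoff and a passage to the limit are understood.

### 2.2. Coefficients

Define $\mathsf A(v)\xi\cdot\xi=\langle v\rangle^\gamma(|\xi|^2+|v\times\xi|^2)$. Its eigenvalues lie in $[\langle v\rangle^{\gamma},\langle v\rangle^{\gamma+2}]\subset[\langle v\rangle^{-3},\langle v\rangle^3]$.

We have $\nabla\cdot A[f]=b[f]$. The function $c[f]=-\nabla\cdot b[f]$ equals $2(\gamma+3)|\cdot|^\gamma*f$, or $8\pi f$ if $\gamma=-3$. If $0\le f\le M\langle v\rangle^{-20}$, then
$$0\le A[f]\le C\mathsf A,\qquad|b[f]|\le C\langle v\rangle^{\gamma+1},\qquad0\le c[f]\le C\langle v\rangle^\gamma .\tag{2.2}$$
If also $\int f\,dv\ge\rho_0$, then
$$A[f]\ge C^{-1}\mathsf A .\tag{2.3}$$

These standard bounds follow from the formula $A[f]\xi\cdot\xi=\int|v-w|^\gamma|(v-w)\times\xi|^2f(w)\,dw$. For (2.2), split the convolutions at $|v-w|=\langle v\rangle/2$. For (2.3), let $|\xi|=1$. Mass $\rho_0/2$ lies in a fixed ball and outside a thin tube of fixed radius around $v+\mathbb R\xi$. On that set $|v-w|\approx\langle v\rangle$ and $|(v-w)\times\xi|\gtrsim1+|v\times\xi|$.

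### 2.3. Interior Hölder estimate

Let
$$Q_r(z_0)=\{t_0-r^2<t\le t_0,\ |x-x_0-(t-t_0)v_0|<r^3,\ |v-v_0|<r\}.$$
We use the following theorem of Golse, Imbert, Mouhot and Vasseur [GIMV]. Let $u$ be bounded, with $\nabla u\in L^2$, and let $Yu=\nabla\cdot(A\nabla u)+B\cdot\nabla u+S$ in $Q_1(0)$. Assume the coefficients are measurable, $\Lambda^{-1}\le A\le\Lambda$ and $|B|\le\Lambda$. Then
$$\|u\|_{C^\alpha(Q_{1/2}(0))}\le C(\|u\|_\infty+\|S\|_\infty),$$
where $C$ and $\alpha>0$ depend only on $\Lambda$. We may take $\alpha\le1/3$.

**Lemma 2.1.** *Let $g$ be as in Theorem 1. If $Q_r(z_0)\subset U$ and $\varrho\le r\le1$, then*
$$\operatorname{osc}_{Q_\varrho(z_0)}g\le C\langle v_0\rangle^{-19}(\varrho/r)^\alpha .$$

*Proof.* Let $L=\mathsf A(v_0)^{1/2}$ and $r'=r\langle v_0\rangle^{-3/2}$. The map
$$(t,x,v)\mapsto(t_0+r'^2t,\ x_0+r'^2tv_0+r'^3Lx,\ v_0+r'Lv)$$
sends $Q_1(0)$ into $Q_r(z_0)$. The pullback of $g$ solves the equation above with matrix $L^{-1}A[g]L^{-1}$, drift $-r'L^{-1}b[g]$ and source $r'^2c[g]g$. By (2.2) and (2.3), $\Lambda$ is uniform, and both the solution and the source are $O(\langle v_0\rangle^{-20})$.

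The preimage of $Q_\varrho(z_0)$ lies in $Q_{\varrho'}(0)$ with $\varrho'=\langle v_0\rangle^3\varrho/r$. Apply the theorem if $\varrho'\le1/2$, and the bound on $g$ otherwise. ∎

### 2.4. A weight

For a large constant $K_0$ put
$$W=\frac{\langle v\rangle^{20}}{(\langle v\rangle^2+|x|^2)^2}\Big(1+K_0\frac{(v\cdot n)_+}{\langle v\rangle^2}\Big).$$
Then
$$\langle x\rangle^{-4}\langle v\rangle^{16}\le W\le C\langle x\rangle^{-4}\langle v\rangle^{20},\qquad|YW|\le CW .\tag{2.4}$$

**Lemma 2.2.** *Let $\phi=\phi(v)=O(\langle v\rangle^{-20})$. If $K_0$ is large, then for $x\in\partial\Omega$,*
$$\int(\mathcal R\phi)^2W(v\cdot n)_-\,dv\le\int\phi^2W(v\cdot n)_+\,dv .\tag{2.5}$$
*Let $0\le f\le M\langle v\rangle^{-20}$, $A=A[f]$, $b=b[f]$ and $\nabla\phi\in L^2_{\rm loc}$. For any vector field $\Gamma$,*
$$-2\int(A\nabla\phi-b\phi+\Gamma)\cdot\nabla(W\phi)\,dv\le\int W\big(-A\nabla\phi\cdot\nabla\phi+C\phi^2+3A^{-1}\Gamma\cdot\Gamma\big)dv,\tag{2.6}$$
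*provided the terms on the right are integrable. When $\Gamma=0$, no lower bound on $A$ is needed.*

*Proof.* By convexity it suffices to prove (2.5) for $\iota=0$ and $\iota=1$. The first case holds because $W(v)\le W(v^*)$ when $v\cdot n<0$. The second follows from Cauchy–Schwarz and the bounds
$$\int W^{-1}(v\cdot n)_+\,dv\le CK_0^{-1}\langle x\rangle^4,\qquad\int\mathcal M^2W(v\cdot n)_-\,dv\le C\langle x\rangle^{-4},$$
in which $C$ does not depend on $K_0$.

For (2.6), integrate by parts to get $2\int b\phi\cdot\nabla(W\phi)=\int\phi^2(c[f]W+b\cdot\nabla W)$. By Young's inequality it remains to check that
$$A\nabla W\cdot\nabla W\le CW^2,\qquad c[f]+b\cdot\nabla W/W\le C .$$
We have $\nabla W/W=kv\langle v\rangle^{-2}+O(\langle v\rangle^{-2})$ with $16\le k\le20$. So (2.2) gives the first bound, and also the second if $\gamma\le0$. If $0<\gamma\le1$, put $\rho=\int f\,dv$. Expanding the kernels gives
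$$c[f]\le2(\gamma+3)\rho|v|^\gamma+C,\qquad b\cdot v\langle v\rangle^{-2}\le-2\rho|v|^\gamma+C .$$
The second bound follows because $k\ge\gamma+3$. ∎

## 3. The dissipation of one solution

In §§3–5 we assume $T\le1$. Let $g$ be as in Theorem 1, and set
$$D=A[g]\nabla g\cdot\nabla g,\qquad m(y)=\int\langle v\rangle^{32}D\,dv .$$
Extend $m$ by zero to $\mathbb R^4$ and write $m(B)=\int_Bm\,dy$.

**Proposition 3.1.** *There is $\beta\in(0,1]$ such that, for all $y_0=(t_0,x_0)\in\mathbb R^4$ with $t_0\le T/2$ and all $0<\ell\le t_0/4$,*
$$m(B_\ell(y_0))\le C\ell^3(\ell/t_0)^\beta .$$

### 3.1. Local energy inequality

Let $\chi(y)\ge0$ and $\phi(v)$ be compactly supported and Lipschitz, with $\chi$ supported in $0<t<T$. Let $\bar g$ be bounded and locally Lipschitz, and put $e=g-\bar g$. Then
$$Ye=\nabla\cdot(A[g]\nabla g)-b[g]\cdot\nabla g+c[g]g-Y\bar g .$$
Apply (2.1) to $e^2$ with $\varphi=\chi\phi^2$. We have $|A[g]|+A[g]^{-1}b[g]\cdot b[g]+c[g]\le C\langle v\rangle^3$, so Young's inequality gives
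$$\begin{aligned}\int\chi\phi^2D\le{}&\int e^2\phi^2Y\chi-\int_\Sigma e^2\phi^2\chi\,v\cdot n\\&+C\int\chi\langle v\rangle^3\Big[(e^2+g^2)(\phi^2+|\nabla\phi|^2)+\phi^2\big(|\nabla\bar g|^2+|eY\bar g|\big)\Big].\end{aligned}\tag{3.1}$$
When $\bar g=0$, truncation extends (3.1) to all $\phi$ with $|\phi|+|\nabla\phi|=O(\langle v\rangle^{16})$.

A *standard cutoff* is a function $\chi$ with $\mathbf 1_{B_\ell(y_0)}\le\chi\le\mathbf 1_{B_{2\ell}(y_0)}$ and $|\nabla_y\chi|\le C/\ell$. With such $\chi$, $\bar g=0$ and $\phi=\langle v\rangle^{16}$, we obtain the first of the bounds
$$m(B_\ell(y_0))\le C\ell^3,\qquad m\big((0,T)\times B_1(x_0)\big)\le C .\tag{3.2}$$
For the second, repeat the computation with $\chi=\chi(x)$ on $[t_1,T]$. The extra term at time $t_1$ is bounded, and we let $t_1\to0$. In particular $\nabla g\in L^2_{\rm loc}$ up to $t=0$.

### 3.2. Boundary values

Let $R\ge2$. Call $z\in(0,T)\times\overline\Omega\times\mathbb R^3$ *$R$-outgoing* if $|v|\le R$ and $v\cdot n(x)\ge1/R$. Call it *$R$-incoming* if $|v|\le R$ and $v\cdot n(x)\le-1/R$. Call $z,z'$ *$r$-close* if $|y-y'|\le r^3$ and $|v-v'|\le r$.

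Put $z_\sigma=(t-\sigma,x-\sigma v,v)$ and $\sigma_R=c_0R^{-3}$. For a small $c_0>0$, every $R$-outgoing $z$ satisfies $v\cdot n(x-\sigma v)\ge1/(2R)$ for $0\le\sigma\le\sigma_R$. Hence $d(x-\sigma v)\ge\sigma/(2R)$ for these $\sigma$.

**Lemma 3.2.** *(a) The function $g$ extends continuously to $\Sigma_+$. If $z$ is $R$-outgoing and $0<\sigma\le\frac12\min(t,\sigma_R)$, then*
$$|g(z)-g(z_\sigma)|\lessapprox(\sigma/t)^{\alpha/6}.$$

*(b) There is $\beta_1>0$ with the following property. If $z,z'\in\Sigma_-$ are $R$-incoming and $r$-close, with $t'\le t$, then*
$$|\mathcal Rg(z)-\mathcal Rg(z')|\lessapprox(r^2/t')^{\beta_1}.$$

*Proof.* (a) The lower bound on $d(x-\sigma v)$ shows that $Q_\varrho(z_\sigma)\subset U$ for
$$\varrho=\min\{(t/2)^{1/2},(\sigma_R/2)^{1/2},(\sigma/2R)^{1/3}\}.$$
Moreover $\sqrt\sigma/\varrho\lessapprox(\sigma/t)^{1/6}$. By Lemma 2.1, or by boundedness if $2R\sqrt\sigma>\varrho$,
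$$|g(z'')-g(z_\sigma)|\lessapprox(\sigma/t)^{\alpha/6}\quad\text{for all }z''\in Q_{2R\sqrt\sigma}(z_\sigma)\cap U .\tag{3.3}$$
In particular $|g(z_\sigma)-g(z_{\sigma/2})|\lessapprox(\sigma/t)^{\alpha/6}$. Summing over dyadic scales shows that $g(z_\sigma)$ converges as $\sigma\to0$, at the stated rate and locally uniformly in $z$. This proves (a).

(b) First let $z,z'\in\Sigma_+$ be $R$-outgoing and $r$-close, with $t'\le t$. We claim that
$$|g(z)-g(z')|\lessapprox(r^2/t')^{\alpha/6}.\tag{3.4}$$
This is trivial unless $\sigma:=r^2\le\frac12\min(t',\sigma_R)$. In that case $z'_\sigma\in Q_{2Rr}(z_\sigma)$, and the claim follows from (a) and (3.3).

Now we may assume $r^2\le t'$. Let $j(y)=\int g(y,w)(w\cdot n)_+\,dw$. For any $P\ge2$, apply (3.4) to the velocities that are $P$-outgoing at both $y$ and $y'$. The other velocities are large or nearly tangent. Thus
$$|j(y)-j(y')|\le CP^C(r^2/t')^{\alpha/6}+C/P+Cr^3 .$$
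Optimizing in $P$ gives $|j(y)-j(y')|\le C(r^2/t')^{\beta_1}$ for some $\beta_1\in(0,\alpha/6]$.

Finally, the specular reflections of the two points in (b) are $R$-outgoing and $CRr$-close, so (3.4) applies to them. Since $\iota$ and $\mathcal M$ are Lipschitz, (b) follows. ∎

### 3.3. Proof of Proposition 3.1

Put $\varepsilon=\ell/t_0$. By (3.2) we may assume $\varepsilon$ is small.

**Step 1: interior balls.** Suppose $B_{K\ell}(y_0)\subset(0,T)\times\Omega$ with $K\ge40$. Fix $v$, and consider a chord of $B_{2\ell}(y_0)$ in direction $(1,v)$, with forward endpoint $y$. The chord, lifted to velocity $v$, lies in $Q_\varrho(y,v)$ with $\varrho^2=5\ell/\langle v\rangle$. Also $Q_r(y,v)\subset U$ for $r^2=K\ell/(8\langle v\rangle)$. By Lemma 2.1, the oscillation of $g^2$ on the chord is at most $C\langle v\rangle^{-39}K^{-\alpha/2}$.

For a standard cutoff $\chi$, the integral of $Y\chi$ over each chord is zero. Therefore
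$$\Big|\int g^2Y\chi\,dy\Big|\le C\langle v\rangle^{-38}K^{-\alpha/2}\ell^3 .$$
Using (3.1) with $\bar g=0$ and $\phi=\langle v\rangle^{16}$, and noting that $\ell\le1/K$, we get
$$m(B_\ell(y_0))\le C\ell^3K^{-\alpha/2}.\tag{3.5}$$

**Step 2: balls centred on the boundary.** Let $x_0\in\partial\Omega$, and let $R\ge2$ be such that $R^4\varepsilon$ is small. Set
$$\phi_\pm(v)=\eta\big(\pm Rv\cdot n(x_0)/2\big)\big(1-\eta(2|v|/R)\big),\qquad\phi_0=1-\phi_+-\phi_- .\tag{3.6}$$
Then $\phi_0^2+\phi_+^2+\phi_-^2\ge1/3$. If $|y-y_0|\le6R^2\ell$ and $x\in\overline\Omega$, then $(y,v)$ is $R$-outgoing for $v\in\operatorname{supp}\phi_+$ and $R$-incoming for $v\in\operatorname{supp}\phi_-$. We bound the three contributions to $m(B_\ell(y_0))$.

*Grazing and large velocities.* We have $\int_{\operatorname{supp}\phi_0}\langle v\rangle^{-4}dv\le C/R$. Apply (3.1) with a standard cutoff, $\bar g=0$ and $\phi=\langle v\rangle^{16}\phi_0$. The contribution is at most $C\ell^3/R+CR^2\ell^4$.

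*Outgoing velocities.* Apply (3.1) with $\bar g=0$, $\phi=\phi_+$ and $\chi_k=\chi\min(1,kd)$ on $\{d\ge0\}$, where $\chi$ is a standard cutoff. There is no boundary term, and $\int|Y\chi_k|\,dy\le CR\ell^3$ uniformly in $k$.

Along a chord of $B_{2\ell}(y_0)$ the function $d$ is strictly decreasing. So the part of the chord where $d>0$ is a single segment, and $\chi_k$ vanishes at both its ends. By Lemma 3.2(a), the oscillation of $g^2$ on this segment is $\lessapprox\varepsilon^{\alpha/6}$. Argue as in Step 1 and let $k\to\infty$. The contribution is $\lessapprox\ell^3\varepsilon^{\alpha/6}$.

*Incoming velocities.* On $\{d\ge0\}$ take
$$\chi=\Big(2-\frac{|y-y_0|+2R^2d(x)}{3R^2\ell}\Big)_+ .$$
Then $\chi\ge1$ on $B_\ell(y_0)$ and $\chi=0$ outside $B_{6R^2\ell}(y_0)$. For $v\in\operatorname{supp}\phi_-$ we have $Yd\ge1/R$ on this ball and $\langle v\rangle\le2R$. Hence $Y\chi\le0$.

Let $r^2=\sqrt{\ell t_0}$, so that $r^2/t_0=\ell/r^2=\sqrt\varepsilon$. Let $\mathcal S$ be the set of points of $\Sigma$ with $|y-y_0|\le6R^2\ell$ and $v\in\operatorname{supp}\phi_-$. For $z\in\mathbb R^7$ define
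$$g_*(z)=\min\Big\{M,\ \inf_{z'\in\mathcal S}\Big[\mathcal Rg(z')+M\frac{|y-y'|}{r^3}+M\frac{|v-v'|}r\Big]\Big\}.$$
Then $|\nabla_yg_*|\le M/r^3$ and $|\nabla g_*|\le M/r$. The bracket is at least $M$ unless $z,z'$ are $r$-close. So Lemma 3.2(b) and (1.2) give $|g-g_*|\lessapprox\varepsilon^{\beta_1/2}$ a.e. on $\mathcal S$.

We transport $g_*$ into the domain by setting
$$\bar g=g_*(t-\theta,x-\theta v,v),\qquad\theta=\frac d{\max\{Yd,\,1/(2R)\}}.$$
On $\Sigma$ we have $\bar g=g_*$. On the support of $\chi\phi_-$ we have $\theta=d/Yd$, so $\theta+|\nabla\theta|+|1-Y\theta|\lessapprox\ell$. Since $Y(t-\theta,x-\theta v)=(1-Y\theta)(1,v)$, it follows that
$$|Y\bar g|+|\nabla\bar g|\lessapprox\ell/r^3+1/r\le2/r .$$
By (3.1) with $\phi=\phi_-$, the contribution is
$$\lessapprox\ell^3\varepsilon^{\beta_1}+\ell^4/r^2=\ell^3(\varepsilon^{\beta_1}+\varepsilon^{1/2}).$$

Adding the three contributions gives $m(B_\ell(y_0))\le C\ell^3(R^{-1}+R^C\varepsilon^{\beta_1})$. Take $R$ to be a small negative power of $\varepsilon$. Then, for some $\beta_2\in(0,1]$,
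$$m(B_\ell(y_0))\le C\ell^3\varepsilon^{\beta_2}\qquad(x_0\in\partial\Omega).\tag{3.7}$$

**Step 3: general balls.** Let $K=\varepsilon^{-\beta_2/8}$. If $\operatorname{dist}(x_0,\partial\Omega)\ge K\ell$, then either $m(B_\ell(y_0))=0$ or (3.5) applies. Otherwise $B_\ell(y_0)\subset B_{2K\ell}(t_0,x_1)$ for some $x_1\in\partial\Omega$. Then (3.7) gives the bound $C\ell^3K^4\varepsilon^{\beta_2}=C\ell^3\varepsilon^{\beta_2/2}$. ∎

## 4. Negative-order hypoellipticity up to the boundary

Let $U_\tau=(0,\tau)\times\Omega\times\mathbb R^3$ with $\tau\le T$. Unmarked norms are $L^2$ norms, and boundary integrals are over $0<t<\tau$. The following estimate needs no initial or boundary condition.

**Proposition 4.1.** *Suppose that $\langle x\rangle^2\langle v\rangle^{10}u$ is bounded, that $Yu=\nabla\cdot G+S$ in $U_\tau$, and that*
$$\sup_t\|u(t)\|^2+\|\langle v\rangle^2u\|^2+\|\nabla u\|^2+\|G\|^2+\|S\|^2\le E .$$
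*Extend $u$ by zero to $\mathbb R^7$. Then, for $0<s<1/2$,*
$$\|\langle v\rangle^{-1}u\|^2_{H^s(\mathbb R^4_y;H^{-s}(\mathbb R^3_v))}+\int_\Sigma u^2\frac{(v\cdot n)^2}{\langle v\rangle}\le CE,$$
*where $C$ depends only on $s$ and $d$.*

*Proof.* Put $\nu=Yd=-v\cdot n$, so that $|Y\nu|\le C|v|^2$ and $|\nabla\nu|\le1$. For multipliers with $|\varphi|\le1$, (2.1) gives
$$\int u^2Y\varphi+\int_\Sigma u^2\varphi\nu\le CE+2E^{1/2}\|u\nabla\varphi\|.\tag{4.1}$$
The choice $\varphi=\nu/\langle v\rangle$ proves the trace bound.

Fix $\sigma\in(0,1]$ and put $\varrho=(d+\sigma^{3/2})^{1/3}\ge\sqrt\sigma$. Note that
$$Y(\nu/\varrho)=-\tfrac13\varrho^{-2}(\nu/\varrho)^2+O(|v|^2/\varrho).$$

**Step 1: a Hardy inequality for grazing velocities.** We show that
$$J_1:=\int_{|\nu|\le\varrho}u^2\varrho^{-2}\le CE .$$
Take $\varphi=\Phi(\nu/\varrho)$ with $\Phi(q)=q(1-q^2)_+$. Then $\varphi\nu\ge0$, and $\varphi$ vanishes for $|\nu|\ge\varrho$. For $|\nu|<\varrho$,
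$$Y\varphi=\varrho^{-2}p_0(\nu/\varrho)+O(|v|^2/\varrho),\qquad|\nabla\varphi|\le C/\varrho,$$
where $p_0(q)=q^4-q^2/3$. Thus (4.1) gives
$$\int_{|\nu|\le\varrho}u^2\varrho^{-2}p_0(\nu/\varrho)\le CE+C(EJ_1)^{1/2}.$$

We have $\int_{-1}^1p_0=8/45>0$. Subtracting the mean and using Poincaré's inequality, we find constants $C_1,C_2>0$ with
$$\int_{-1}^1F^2\le C_1\int_{-1}^1p_0F^2+C_2\int_{-1}^1F'^2\quad\text{for all }F\in H^1(-1,1).$$
Where $d<d_0$, apply this in the variable $\nu/\varrho$ on each velocity line parallel to $n(x)$. Where $d\ge d_0$, the factor $\varrho^{-2}$ is bounded. We obtain $J_1\le CE+C(EJ_1)^{1/2}$. Since $J_1$ is finite, $J_1\le CE$.

**Step 2: the boundary layer.** Let $Z=\{d<4\sigma|\nu|\}$ and $\Psi=\eta(2|\nu|/\varrho)$. Take
$$\varphi=\operatorname{sgn}(\nu)\,\Psi\min\{1,\,d/(4\sigma|\nu|)\},$$
which vanishes on $\Sigma$. On the support of $\Psi$ we have $|\nu|\ge\sqrt\sigma/2$. Hence
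$$Y\varphi\ge\Psi\mathbf 1_Z\Big(\frac1{4\sigma}-\frac{C|v|^2}{\sqrt\sigma}\Big)-C\Big(\frac1{\varrho^2}+\frac{|v|^2}\varrho\Big)\mathbf 1_{|\nu|\le\varrho},$$
$$|\nabla\varphi|\le\frac{C\Psi\mathbf 1_Z}{\sqrt\sigma}+\frac C\varrho\mathbf 1_{|\nu|\le\varrho}.$$
Put $J_2=\sigma^{-1}\int_Z\Psi u^2$. By (4.1) and Step 1, $J_2\le CE+C(EJ_2)^{1/2}$, so $J_2\le CE$.

Consider a point with $d\le2\sigma(|\nu|+\sqrt\sigma)$. If $|\nu|>\varrho$, the point lies in $Z$ and $\Psi=1$ there. If $|\nu|\le\varrho$, then $\varrho^3\le5\sigma\varrho$, so $\varrho^2\le5\sigma$. Together with the bound on $\sup_t\|u(t)\|$, this gives
$$\int_{\mathcal L}u^2\le C\sigma E,\qquad\mathcal L=\{d\le2\sigma(|\nu|+\sqrt\sigma)\}\cup\{t\le2\sigma\}\cup\{t\ge\tau-2\sigma\}.\tag{4.2}$$

**Step 3: removing the layer.** Let
$$\zeta=\eta\Big(\frac d{\sigma(|\nu|+\sqrt\sigma)}\Big)\,\eta\Big(\frac t\sigma\Big)\,\eta\Big(\frac{\tau-t}\sigma\Big),\qquad w=\zeta u .$$
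Then $\zeta=1$ outside $\mathcal L$, and $\zeta=0$ near $\partial U_\tau$. Also $|\nabla\zeta|\le C/\sqrt\sigma$ and $|Y\zeta|\le C/\sigma+C|v|^2/\sqrt\sigma$. On all of $\mathbb R^7$,
$$Yw=\nabla\cdot G'+S',\qquad G'=\zeta G,\qquad S'=\zeta S-G\cdot\nabla\zeta+uY\zeta .$$
By (4.2),
$$\sigma^{-1}\|u-w\|^2+\|\nabla w\|^2+\|G'\|^2+\sigma\|S'\|^2\le CE .\tag{4.3}$$

**Step 4: regularity along trajectories.** Take the Fourier transform in $y$, with dual variable $\Xi=(\xi_0,\xi)$, and put $\omega=\xi_0+v\cdot\xi$. For fixed $\Xi$ we have $i\omega\hat w=\nabla\cdot\hat G'+\hat S'$. With norms in $L^2_v$, set
$$N=\|\nabla\hat w\|^2+\|\hat G'\|^2+\sigma\|\hat S'\|^2,\qquad\Lambda=\max(1/\sigma,|\xi|^{2/3}),\qquad\psi=\eta(2|\omega|/\Lambda).$$
Multiply the equation by $\overline{\hat w}\,\psi^2/\omega$ and integrate in $v$. Since $|\nabla(\psi^2/\omega)|\le C\psi|\xi|\Lambda^{-2}\le C\psi\sqrt\sigma$, we get
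$$\|\psi\hat w\|^2\le2\sigma\|\hat G'\|\|\nabla\hat w\|+C\big(\sqrt\sigma\|\hat G'\|+\sigma\|\hat S'\|\big)\|\psi\hat w\|.$$
Hence $\int_{|\omega|\ge\Lambda}|\hat w|^2dv\le C\sigma N$.

Suppose $\Lambda>1/\sigma$. The velocity translation by $2\Lambda\xi/|\xi|^2$ has length $2\Lambda^{-1/2}\le2\sqrt\sigma$, and it maps $\{|\omega|<\Lambda\}$ into $\{|\omega|\ge\Lambda\}$. So
$$\int_{|\omega|<\Lambda}|\hat w|^2dv\le2\int_{|\omega|\ge\Lambda}|\hat w|^2dv+8\sigma\|\nabla\hat w\|^2 .$$
In all cases $\int_{|\omega|\ge1/\sigma}|\hat w|^2dv\le C\sigma N$. Integrating in $\Xi$ and using (4.3),
$$\int_{|\omega|\ge1/\sigma}|\hat u|^2\,dv\,d\Xi\le C\sigma E\qquad(0<\sigma\le1).$$
Summing over dyadic $\sigma$ gives $\||\omega|^s\hat u\|^2_{L^2(\mathbb R^7)}\le CE$ for $s<1/2$.

**Step 5: averaging.** For $s<1/2$, the one-dimensional fractional Hardy inequality in the direction of $\xi$ gives
$$\big\||\xi|^s|\omega|^{-s}\phi\big\|_{L^2_v}\le C\|\phi\|_{H^s}.$$
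Since $|\Xi|\le|\omega|+2\langle v\rangle|\xi|$, it follows that
$$|\Xi|^s\Big|\int\frac{\hat u\,\phi}{\langle v\rangle}dv\Big|\le\int|\omega|^s|\hat u||\phi|\big(1+2|\xi|^s|\omega|^{-s}\big)dv\le C\||\omega|^s\hat u\|_{L^2_v}\|\phi\|_{H^s}.$$
Take the supremum over $\phi$, square, and integrate in $\Xi$. ∎

## 5. Proof of Theorem 1

With $\beta$ from Proposition 3.1, fix
$$\kappa=\tfrac1{1100},\qquad s=\tfrac12-\tfrac{\kappa\beta}8 .$$
Let $\tau\le T/2$ be small. No constant below depends on $\tau$.

The difference $h=f-g$ satisfies (1.2), $h(0)=0$ and
$$Yh=\nabla\cdot F,\qquad F=A[f]\nabla h-b[f]h+\Gamma,\qquad\Gamma=A[h]\nabla g-b[h]g .$$
Set
$$u=\langle x\rangle^{-2}\langle v\rangle^6h\,\mathbf 1_{U_\tau},\qquad u_1=\langle v\rangle^{-1}u,\qquad I=\int\|u_1(y,\cdot)\|^2_{H^{-s}}\,m(y)\,dy .$$
By (3.2), $I$ is finite. We will show that $I\le C\tau^{\kappa\beta/2}I$.

### 5.1. The energy is controlled by $I$

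Near the origin, $a\in W^{1,p}$ for every $p<3/2$. Since $s<1/2$, Sobolev embedding gives $a\in H^s_{\rm loc}$. Away from the origin, $|a|+|\nabla a|\le C\langle\cdot\rangle^3$. Hence $\|\langle\cdot\rangle^{-5}a(v-\cdot)\|_{H^s}\le C\langle v\rangle^3$, and by duality
$$\langle x\rangle^{-2}|A[h](v)|\le C\langle v\rangle^3\|u_1\|_{H^{-s}} .$$
We also have
$$|b[h]|\le2\big(|\cdot|^{-2}\mathbf 1_{B_1}\big)*|h|+C\langle v\rangle^2\|\langle\cdot\rangle^4h\|_{L^2_v}.$$
Since $|\nabla g|^2\le C\langle v\rangle^3D$ and $g\le M\langle v\rangle^{-20}$, these bounds give
$$\int\langle x\rangle^{-4}\langle v\rangle^{23}|\Gamma|^2dv\le C\|u_1\|^2_{H^{-s}}\,m+C\int Wh^2dv .$$

Apply (2.1) to $h^2$ with $\varphi=W$. All terms are integrable, by (3.2) for $f$ and for $g$. The boundary term is nonnegative by (2.5). Moreover $WA[f]^{-1}\le C\langle x\rangle^{-4}\langle v\rangle^{23}$. So (2.4), (2.6) and Grönwall's lemma give
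$$\sup_{t\le\tau}\int Wh^2\,dx\,dv+\int_{U_\tau}\Big(WA[f]\nabla h\cdot\nabla h+\langle x\rangle^{-4}\langle v\rangle^{23}|\Gamma|^2\Big)\le CI .\tag{5.1}$$

By (2.2)–(2.4), it follows that $\int_{U_\tau}\langle x\rangle^{-4}\langle v\rangle^{12}(|\nabla h|^2+|F|^2)\le CI$. With $w_0=\langle x\rangle^{-2}\langle v\rangle^6$ we have, in $U_\tau$,
$$Yu=\nabla\cdot(w_0F)-F\cdot\nabla w_0+hYw_0 .$$
Thus Proposition 4.1 applies with $E=CI$, and
$$\|u_1\|^2_{H^s_yH^{-s}_v}\le CI .\tag{5.2}$$
Together with the trace bound of that proposition, these estimates also show that the measure
$$\mathcal E(B)=\int_{U_\tau\cap\{x\in B\}}\frac{h^2+|F|^2}{\langle x\rangle^4}+\int_{\Sigma\cap\{t<\tau,\,x\in B\}}\frac{h^2(v\cdot n)^2\langle v\rangle^4}{\langle x\rangle^4}$$
on $\mathbb R^3$ has total mass at most $CI$.

### 5.2. Coarse averages are small

A *dyadic length* is a number $2^{-j}\tau$ with $j\ge0$. For a dyadic length $\ell$, let $\mathbb E_\ell$ denote averaging in $y$ over the cubes of the grid $\ell\mathbb Z^4$.

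**Lemma 5.1.** *Let $\lambda,\ell$ be dyadic lengths with $\lambda^{1+\kappa}\le\ell\le\lambda$. Then*
$$\int_{0<t<\lambda}\|\mathbb E_\ell u_1\|^2_{H^{-s}}\,dy\le C\lambda^{1+2\kappa}I .$$

*Proof.* Put $R=\lambda^{-\kappa}$ and $P=\lambda^{-1/20}$. Since $\tau$ is small, $2\le R\le P$. Write
$$[\varphi]=\|\varphi\|_\infty+\lambda\|\nabla_y\varphi\|_\infty+\|\nabla\varphi\|_\infty .$$
For $x_0\in\lambda\mathbb Z^3$, let $\mathcal N(x_0)$ be the supremum of $\langle x_0\rangle^{-2}|\int_{U_\lambda}h\varphi|$ over Lipschitz functions $\varphi$ on $\mathbb R^7$ with $[\varphi]\le1$ and support in $\{|x-x_0|\le2\lambda,\ |v|\le R\}$.

**Step 1: testing along trajectories.** We claim that
$$\mathcal N(x_0)\le CR^2P^{-1/2}\lambda^{5/2}\,\mathcal E(B_{3R\lambda}(x_0))^{1/2}+CP^8\lambda^3\,\mathcal E(B_{4P\lambda}(x_0))^{1/2}.\tag{5.3}$$

Given $\varphi$, set
$$\psi(t,x,v)=\int_t^\lambda\varphi(t',x+(t'-t)v,v)\,dt'\quad(0\le t\le\lambda),$$
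and $\psi=0$ for $t\ge\lambda$. On $U_\lambda$ we have $Y\psi=-\varphi$. Also $[\psi]\le CR\lambda$, and $\psi$ is supported in $\{|x-x_0|\le2R\lambda,\ |v|\le R\}$. Since $h(0)=0$, (2.1) gives
$$\int_{U_\lambda}h\varphi=-\int_{U_\lambda}F\cdot\nabla\psi-\int_\Sigma h\psi\,v\cdot n .$$
By Cauchy–Schwarz, the first integral on the right contributes at most $CR^4\lambda^3\mathcal E(B_{3R\lambda}(x_0))^{1/2}$ to $\mathcal N(x_0)$. This is bounded by the second term of (5.3).

The boundary integral vanishes unless some $x_1\in\partial\Omega$ satisfies $|x_1-x_0|\le2R\lambda$. In that case, by (1.2), it equals $\int_{\Sigma_+}h\psi_1\,v\cdot n$, where
$$\psi_1=\psi-(1-\iota)\psi(t,x,v^*)-\iota\int\psi(t,x,w)\mathcal M(x,w)(w\cdot n)_-\,dw .$$
This formula defines $\psi_1$ for all $x\in\mathbb R^3$. We have $[\psi_1]\le CR\lambda$, and $\psi_1=0$ if $t\ge\lambda$ or $|x-x_0|\ge2R\lambda$.

Let $\phi_+$ be the cutoff (3.6), with $P$ and $x_1$ in place of $R$ and $x_0$. Split $\psi_1=(1-\phi_+)\psi_1+\phi_+\psi_1$.

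On $\Sigma_+$, the first part is supported where $|v|\ge P/2$ or $v\cdot n\le5/P$. The integral of $\langle v\rangle^{-4}$ over its support is therefore at most $C\lambda(R\lambda)^2/P$. By Cauchy–Schwarz, this part contributes at most the first term of (5.3).

We extend the second part backwards along trajectories. For $t\ge0$, $x\in\overline\Omega\cap B_{4P\lambda}(x_0)$ and $v\in\operatorname{supp}\phi_+$, we have $v\cdot n(x)\ge1/P$. There we define
$$\psi_2=\phi_+(v)\,\psi_1(t+\theta,x+\theta v,v),\qquad\theta=\frac d{v\cdot n}\ge0 .$$
If $\psi_2\ne0$, then $t+\theta<\lambda$ and $|x-x_0|\le3P\lambda$. So the extension of $\psi_2$ by zero is Lipschitz. It vanishes at $t=\lambda$ and on $\Sigma_-$, and it equals $\phi_+\psi_1$ on $\Sigma_+$.

On its support, $|1+Y\theta|\le CP^3\lambda$ and $|\nabla\theta|\le P\lambda$. Hence $|Y\psi_2|+|\nabla\psi_2|\le CP^5\lambda$. The support has measure at most $CP^6\lambda^4$. By (2.1),
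$$\int_{\Sigma_+}h\phi_+\psi_1\,v\cdot n=\int_{U_\lambda}\big(hY\psi_2-F\cdot\nabla\psi_2\big).$$
By Cauchy–Schwarz, this contributes at most the second term of (5.3). The claim is proved.

The two families of balls in (5.3) have overlap at most $CR^3$ and $CP^3$. Therefore
$$\sum_{x_0\in\lambda\mathbb Z^3}\mathcal N(x_0)^2\le C\lambda^5\big(R^7/P+P^{19}\lambda\big)I\le CR^7\lambda^{5+1/20}I .\tag{5.4}$$

**Step 2: passing to averages.** Let $\mathcal Q\subset[0,\lambda]\times(x_0+[0,\lambda]^3)$ be a grid cube of side $\ell$, and let $\|\phi\|_{H^s}\le1$.

Mollify $\langle v\rangle^{-1}\phi$ at scale $R^{-4}$ and multiply by $1-\eta(2|v|/R)$. Since $s\ge1/4$, the resulting function $\tilde\phi$ satisfies
$$\|\tilde\phi-\langle v\rangle^{-1}\phi\|_{L^2}\le C/R,\qquad\|\tilde\phi\|_{W^{1,\infty}}\le CR^{10}.$$
Let $\chi(y)=\min\{1,R^2\ell^{-1}\operatorname{dist}(y,\mathcal Q^c)\}$. Then $\|\chi-\mathbf 1_{\mathcal Q}\|_{L^2}\le C\ell^2/R$ and $\lambda|\nabla_y\chi|\le R^3$.

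The function $\varphi=\langle x_0\rangle^2w_0\chi\tilde\phi$ has the support required in the definition of $\mathcal N(x_0)$, and $[\varphi]\le CR^{19}$. Taking the supremum over $\phi$, we obtain
$$\Big\|\int_{\mathcal Q}u_1\,dy\Big\|_{H^{-s}}\le C\frac{\ell^2}R\|u\|_{L^2(\mathcal Q\times\mathbb R^3)}+CR^{19}\mathcal N(x_0).$$

Square this, multiply by $\ell^{-4}\le R^4\lambda^{-4}$, and sum over $\mathcal Q$. Each $x_0$ occurs at most $R^4$ times, and $\|u\|^2_{L^2(U_\lambda)}\le C\lambda I$ by (5.1). Using (5.4),
$$\int_{0<t<\lambda}\|\mathbb E_\ell u_1\|^2_{H^{-s}}\,dy\le C\lambda\big(R^{-2}+R^{53}\lambda^{1/20}\big)I .$$
Both terms in parentheses equal $\lambda^{2\kappa}$. ∎

### 5.3. Conclusion

Fix a dyadic length $\lambda$, and let $\ell$ be the dyadic length in $[\lambda^{1+\kappa},2\lambda^{1+\kappa})$. For small $\tau$ we have $\ell\le\lambda/8$. Let $\mu$ be the measure $m\,dy$ restricted to $\lambda/2<t<\lambda$. In this subsection all functions of $y$ take values in $H^{-s}$.

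Let $\ell'\le\ell$ be dyadic. By Proposition 3.1, each grid cube of side $\ell'$ has $\mu$-measure at most $C\ell'^3(\ell'/\lambda)^\beta$. So any function $V$ that is constant on these cubes satisfies
$$\|V\|_{L^2(\mu)}\le C\ell'^{-1/2}(\ell'/\lambda)^{\beta/2}\|V\|_{L^2(\{0<t<\lambda\},\,dy)} .$$
By (5.2) and the fractional Poincaré inequality on cubes,
$$\|(\mathbb E_{\ell'/2}-\mathbb E_{\ell'})u_1\|_{L^2(dy)}\le C\ell'^sI^{1/2}.$$
Finally, $\mathbb E_{\ell'}u_1\to u_1$ Lebesgue-a.e. as $\ell'\to0$, and hence $\mu$-a.e. Telescoping, Fatou's lemma and Lemma 5.1 give
$$\begin{aligned}\|u_1\|_{L^2(\mu)}&\le C\Big(\ell^{-1/2}\lambda^{1/2+\kappa}+\sum_{\ell'\le\ell}\ell'^{\,s-1/2}(\ell'/\lambda)^{\beta/2}\Big)I^{1/2}\\&\le C\big(\lambda^{\kappa/2}+\ell^{-\kappa\beta/8}\lambda^{\kappa\beta/2}\big)I^{1/2}\le C\lambda^{\kappa\beta/4}I^{1/2}.\end{aligned}$$
The last step uses $\ell\ge\lambda^2$.

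Squaring and summing over dyadic $\lambda\le\tau$ gives $I\le C\tau^{\kappa\beta/2}I$. For small $\tau$ this forces $I=0$, and (5.1) then gives $f=g$ on $[0,\tau]$.

Both solutions belong to $C([0,T];L^2_{\rm loc})$, so there is a largest $t_*$ such that $f=g$ on $[0,t_*]$. If $t_*<T$, restarting the argument at $t_*$ gives a contradiction. This proves Theorem 1, for any $T$. ∎

## 6. Proof of Theorem 2

Let $f$ be a bounded weak solution, and write $A=A[f]$, $b=b[f]$. No lower bound on the density is assumed here.

**Lemma 6.1.** *Let $\phi$ be locally Lipschitz on $[0,\tau_0]\times\overline\Omega\times\mathbb R^3$, with $\nabla^2\phi$ locally bounded. Suppose $\phi_+$ is bounded, is supported in a bounded set of velocities, and satisfies $\phi_+^2\le\mathcal R(\phi_+^2)$ on $\Sigma_-$. Suppose also that, for some $\Lambda\ge0$,*
$$2\phi\,(Y\phi-A:\nabla^2\phi)\le\Lambda\phi^2+2A\nabla\phi\cdot\nabla\phi\quad\text{on }\{\phi>0\}.\tag{6.1}$$
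*If $f_0\ge\delta\phi_+^2(0)$, then $f\ge\delta e^{-\Lambda t}\phi_+^2$ for $0\le t\le\tau_0$.*

*Proof.* Let $\psi=\delta e^{-\Lambda t}\phi_+^2$. By (6.1) and $c[f]\ge0$,
$$Y\psi\le A:\nabla^2\psi\le\nabla\cdot(A\nabla\psi-b\psi).$$
So $k=\psi-f$ satisfies $Yk=\nabla\cdot(A\nabla k-bk)+S$, with $S\le0$ locally bounded. Also $k_+\le\mathcal Rk_+$ on $\Sigma_-$.

Apply (2.1) to $k_+^2$ on $[t_1,t]$, with $\varphi$ equal to $W$ times a cutoff in $x$. Use Lemma 2.2 with $\Gamma=0$, discard the dissipation, and remove the cutoff. Letting $t_1\to0$ gives
$$\int Wk_+^2(t)\le C\int_0^t\!\!\int Wk_+^2 .$$
Hence $k_+=0$. ∎

In both cases below, we bound the density from below on an interval $[0,\tau_0]$ whose length does not depend on $\delta$. We then recover the starting hypothesis at time $\tau_0$ with a smaller $\delta$. We decrease $\tau_0$ so that $T/\tau_0$ is an integer, and finitely many repetitions cover $[0,T]$. We may assume $r\le1$.

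**Case (i).** Let
$$C_1=1+2\sup_{|v|\le R_0+2}\operatorname{tr}A,\qquad\tau_0\le\min\{r^2/(2C_1),\ r/(4R_0)\}.$$
Given $x_0$, take $v_0$ from (i). For a smooth path $X$ with $X(0)=x_0$, $X'(0)=v_0$ and $|X'|\le R_0+1$, put
$$\phi=r^2-|x-X(t)|^2-|v-X'(t)|^2-C_1t .$$
Then $f_0\ge\delta\phi_+^2(0)$, and on $\{\phi>0\}$ we have $Y\phi-A:\nabla^2\phi\le|X''||\nabla\phi|$.

First take $X=x_0+tv_0$ and $\Lambda=0$. Lemma 6.1 gives
$$f\ge\delta\big(r^2/4-|v-v_0|^2\big)_+^2\quad\text{for }|x-x_0|\le r/4,\ t\le\tau_0 .$$
Since $x_0$ is arbitrary, the density is bounded below on $[0,\tau_0]$, and (2.3) holds there.

Next, for $|v_1|\le1$, take the cubic path with the same initial values and with $X(\tau_0)=x_0$, $X'(\tau_0)=v_1$. It satisfies $|X'|\le R_0+1$. By (2.3) and Young's inequality, (6.1) holds for a large $\Lambda$ independent of $x_0$ and $v_1$. Hence $f(\tau_0)\ge\delta'>0$ on $\mathbb R^3\times B_1(0)$. This is hypothesis (i) at time $\tau_0$, with the same $r$ and $R_0$.

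**Case (ii).** For a large constant $L$ put
$$\phi_0=(r^2-|v|^2)\big(1+L(v\cdot n)_+^2\big).$$
Let $\phi=\phi_0-q$ with $0\le q\le r^2/2$. On $\Sigma_-$ we have $\phi_+(v)\le\phi_+(v^*)$ and $\phi_+^2\le\mathbf 1_{|v|\le r}$. For $|w|\le r/2$ we have $\phi(w)\ge\frac34r^2L(w\cdot n)_+^2$. So the outgoing flux of $\phi_+^2$ tends to infinity with $L$, uniformly in $x$ and $q$. Fix $L$ so large that $\phi_+^2\le\mathcal R(\phi_+^2)$ for all such $q$.

After decreasing $\delta$, we have $f_0\ge\delta(\phi_0)_+^2$. Let $C_1>0$ bound $|Y\phi_0|+|A:\nabla^2\phi_0|$ on $\{|v|\le r\}$, and let $\tau_0\le r^2/(2C_1)$. Lemma 6.1 with $\phi=\phi_0-C_1t$ and $\Lambda=0$ gives
$$f\ge\delta\big(r^2/2-|v|^2\big)_+^2\quad\text{for }t\le\tau_0 .$$
So the density is bounded below on $[0,\tau_0]$, and (2.3) holds there.

Near $|v|=r$ we have $|\nabla\phi_0|\ge r$, and elsewhere in $\{|v|<r\}$ the function $\phi_0$ is bounded below. Thus (6.1) holds for $\phi=\phi_0$ and large $\Lambda$. Hence $f(\tau_0)\ge\delta e^{-\Lambda\tau_0}(\phi_0)_+^2$, and the argument repeats.

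In both cases the density is bounded below on $(0,T)\times\Omega$. Uniqueness follows from Theorem 1. ∎
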